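\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\renewcommand{\O}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cell}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Covers of the line and Campana points]{Covers of the line and Campana points over function fields}
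\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G50, 14G05, 14H30, 11T55}

\begin{abstract}
We prove that the number of covers of $\P^1$ by a fixed curve over a fixed finite field, with many ramification points over $0$, $1$, and $\infty$, is at most what the dimension of the Hurwitz space predicts, up to a subexponential factor. From this bound we deduce an asymptotic formula with a power saving for the Campana points of every tame log Fano orbifold line with three marked points, over every global function field. As applications, we answer the function field forms of Poonen's question on sums of squareful numbers and of Mazur's question on the number of $abc$ triples.
\end{abstract}

\maketitle

\section{Introduction}

Manin's conjecture predicts the number of rational points of bounded height on a Fano variety. Pieropan, Smeets, Tanimoto, and V\'arilly-Alvarado \cite{PSTV} extended it to Campana points, which are the rational points that meet a boundary divisor only with high multiplicity. The extended problem is already hard in dimension one. For the line with three marked points, it asks for the number of coprime solutions of $a+b=c$ in which every prime factor of $a$, $b$, and $c$ has multiplicity at least $m_0$, $m_1$, and $m_\infty$, respectively. Up to height $B$, the expected order of growth is $B^\chi$, provided that
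\[ \chi=\frac1{m_0}+\frac1{m_1}+\frac1{m_\infty}-1>0. \]
The triples of integers $m_s\geq2$ with $\chi>0$ are $(2,2,m)$, $(2,3,3)$, $(2,3,4)$, and $(2,3,5)$. The case $(2,2,2)$ is a question of Poonen \cite{Poo}.

Over the function field of a curve $C/\F_q$, a solution is a branched cover $C\to\P^1$, and the expected exponent comes from the dimension of a Hurwitz space. But the dimension does not suffice to count points. For covers of degree $d$, B\'ezout's theorem gives bounds of the shape $c^dq^{\dim}$, and when $q$ is fixed, the factor $c^d$ is a power of the height. In this paper we remove that factor.

\subsection{Results}
Let $K$ be a global function field of characteristic $p$, with constant field $\F_q$ and curve $C$. The \emph{special points} of a non-constant $f\in K$ are the geometric points of $C$ at which $f$ takes the value $0$, $1$, or $\infty$. We count them without multiplicity.

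\begin{theorem}[Theorem~\ref{thm:upper}, special case]\label{thm:A}
Let $\eps>0$. The number of $f\in K\setminus K^p$ of degree $d$ with at most $d+b$ special points is $O_{K,\eps}(q^{b+\eps d})$, uniformly in $b$ and $d$.
\end{theorem}

There is no hypothesis on $q$ or $p$, and wild ramification is allowed.

Our main application is to Campana points. Let $\Delta\subset\P^1_K$ be a subscheme that is \'etale of degree $3$ over $K$. Let $\Delta_j$ be its closed points, and let $F_j$ be a binary form defining $\Delta_j$. Give $\Delta_j$ an integer weight $m_j\geq2$. The three geometric points of $\Delta$ then have weights $(m_0,m_1,m_\infty)$, which define $\chi$ as above. Let $S$ be a finite set of places, outside of which the $F_j$ are integral and $\prod F_j$ has unit discriminant. For $v\notin S$, set $(x\cdot\Delta_j)_v=\ord_vF_j(x)$, computed with coordinates of $x$ that are primitive at $v$. For each $v\in S$, fix an open and closed set $\Omega_v\subset\P^1(K_v)$ and a locally constant function $\lambda_v\colon\P^1(K_v)\to\Z$.

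A \emph{Campana point} is a point $x\in\P^1(K)\setminus\Delta$ such that $x\in\Omega_v$ for $v\in S$, and such that for $v\notin S$ we have
\begin{equation}\label{eq:campana}
(x\cdot\Delta_j)_v=0\quad\text{or}\quad(x\cdot\Delta_j)_v\geq m_j\qquad\text{for every }j.
\end{equation}
Its \emph{height} is $h(x)=\deg x+\sum_{v\in S}\lambda_v(x)$. The sets $\Omega_v$ allow for an arbitrary integral model. Let $\varphi\in\PGL_2(K^{\rm sep})$ carry $\Delta$ to $\{0,1,\infty\}$. We call $x$ \emph{separable} if $\varphi(x)$ is not a $p$th power in $K^{\rm sep}$. Let $N(d)$ be the number of separable Campana points of height $d$.

\begin{theorem}\label{thm:B}
Suppose that $\chi>0$ and $p\nmid m_0m_1m_\infty$. There is a $\delta>0$, depending only on the weights, such that
\[ N(d)=c(d)\,q^{\chi d}+O\big(q^{(\chi-\delta)d}\big). \]
The function $c(d)$, given by the convergent sum \eqref{eq:constant}, depends only on $d$ modulo the integer $2/\chi$. It is positive if and only if some Campana point, separable or not, has height congruent to $d$.
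\end{theorem}

Neither the condition on $p$ nor the restriction to separable points can be dropped in general (Remark~\ref{rem:necessary}). The first case of the theorem is Poonen's question for polynomials.

\begin{corollary}\label{cor:squareful}
Let $q$ be odd. The number of triples of coprime non-zero squareful polynomials in $\F_q[t]$ with sum zero and maximum degree $d$, not all $p$th powers, is $c(d)q^{d/2}+O(q^{(1/2-\delta)d})$. Here $c(d)>0$ depends only on $q$ and on $d$ modulo $4$.
\end{corollary}

Mazur \cite{Maz} asked whether the number of $abc$ triples with prescribed bounds on the three radicals is as a probabilistic model predicts. For polynomials, the answer is yes.

\begin{theorem}\label{thm:C}
Let $\alpha_1,\alpha_2,\alpha_3\in(0,1]$, and suppose that $\theta=\alpha_1+\alpha_2+\alpha_3-1>0$. Consider the triples $(a_1,a_2,a_3)$ of coprime non-zero polynomials in $\F_q[t]$ of degree at most $d$, not all $p$th powers, with
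\[ a_1+a_2+a_3=0,\qquad \deg\rad a_i\leq\alpha_i\deg a_i. \]
For every $q$, their number is $q^{\theta d+o(d)}$.
\end{theorem}

\subsection{Connection between Campana points and branched covers}
Suppose that $f$ is tame of degree $d$ and has $d+b$ special points. By Riemann--Hurwitz, its ramification away from these points has degree $b+O(1)$. The corresponding branch points can move, so the Hurwitz space has dimension $b+O(1)$. This is the exponent in Theorem~\ref{thm:A}.

Now let $f$ be a Campana point. Let $Y$ be the set of places where its multiplicity is not a multiple of the relevant weight. Then $f$ is a cover of the stacky line of signature $(m_0,m_1,m_\infty)$ by a copy of $C$ with stack structure along $Y$. Each point of $Y$ lowers $b$ by a definite amount, so Theorem~\ref{thm:A} shows that covers with large $Y$ are rare. The stacky line is the quotient of $\P^1$ by a finite group. Hence the covers with a given $Y$ lift to sections of finitely many ruled surfaces, which we can count when $Y$ is small.

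\subsection{Relationship with previous work}
Over $\Z$, Browning and Van Valckenborgh \cite{BVV} conjectured an asymptotic formula for the weights $(2,2,2)$ and proved the corresponding lower bound. They also proved an upper bound with exponent $3/5$, which Heath-Brown \cite{HB} improved. Bernert and Diao \cite{BD}, and independently van Rijn (see \cite{BD}), recently deduced the conjecture from Vojta's inequality over number fields, as announced in \cite{OAI}. That input does not cover characteristic $p$, where Frobenius pull-backs violate the inequality. Over $\F_q(t)$, Chen, Lehmann, and Tanimoto \cite{CLT} count Campana points on split toric varieties. In dimension one, these have at most two marked points. To our knowledge, no case of Theorem~\ref{thm:B} was known. For Mazur's question over $\Z$, Kane \cite{Kan} obtained the expected exponent when $\theta\geq1$.

The descent to twists of a Galois cover is due to Darmon--Granville \cite{DG} and Beukers \cite{Beu}. Arango-Pi\~neros \cite{AP} used it to count solutions of spherical Fermat equations over $\Z$, which corresponds to $Y=\emptyset$. Our division according to the size of $Y$, and the shape of our leading constant, follow \cite{BVV}. Shute \cite{Shu} showed that over $\mathbf Q$ a constant of this shape differs from the one proposed in \cite{PSTV}. We confirm the order of growth predicted in \cite{PSTV}, and make no claim about that constant.

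The proof of Theorem~\ref{thm:A} uses an auxiliary polynomial in a function and many of its derivatives. The gain from derivatives of high order goes back to Demailly's work on Green--Griffiths jet differentials \cite{Dem}. Interpolation with Hasse derivatives is also the basis of the list decoding algorithm of \cite{BCPZZ}. Our dimension count rests on the concentration of the number of parts of a partition \cite{EL}, which we use through Fristedt's model \cite{Fri}. Our zero estimate adapts the proof of the Schwartz--Zippel lemma with multiplicities \cite{DKSS}. The idea of gaining from data shared by many solutions appears, in a different form, in \cite[\S2]{BD}.

\subsection{Outline of the paper}
We prove Theorem~\ref{thm:A} in Section~\ref{sec:covers}, Theorem~\ref{thm:B} and Corollary~\ref{cor:squareful} in Section~\ref{sec:campana}, and Theorem~\ref{thm:C} in Section~\ref{sec:abc}. Appendix~\ref{sec:ruled} gives the count of sections of a ruled surface in the uniform form that Section~\ref{sec:campana} requires.

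\subsection{Notation and conventions}
The genus of $C$ is $g$. We write $\overline C$ for $C_{\overline\F_q}$ and $\overline K$ for its function field. A \emph{point} of $\overline C$ is a closed point, and a \emph{place} is a closed point of $C$. We set $q_v=q^{\deg v}$. The degree of $x\in\P^1(K)$ is the degree of the map $C\to\P^1$ that it defines. A special point is \emph{wild} if its multiplicity is divisible by $p$, and \emph{tame} otherwise. Implied constants may depend on $K$, on $\eps$, and on fixed data such as $\Delta$, $S$, $\Omega_v$, and $\lambda_v$.

\section{Covers with few special points}\label{sec:covers}

The aim of this section is to show that a cover is nearly determined by its wild special points together with a congruence of the expected size. We first construct an auxiliary polynomial (\S\ref{sec:aux}). We then show that it vanishes to almost the largest possible order at each cover (\S\ref{sec:vanish}), and that this can happen for few covers (\S\ref{sec:zero}). Summing over the congruences gives the upper bound (\S\ref{sec:sum}).

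Fix $t\in K\setminus K^p$, and let $D_i$ be the Hasse derivatives with respect to $t$. The map $f\mapsto f(t+\tau)=\sum_i(D_if)\tau^i$ is a ring homomorphism. Fix a finite set $\cS$ of points containing the poles and the ramification points of $t$, and fix $P_0\in\cS$. Let $\O_P$ be the complete local ring at $P$. For $P\notin\cS$, the function $\varpi=t-t(P)$ is a uniformizer. If $f$ has order $l$ at such a point, then
\begin{equation}\label{eq:taylor}
f(t+\tau)/f=(1+\tau/\varpi)^lW(\tau),\qquad W\in1+\tau\O_P[[\tau]].
\end{equation}

\begin{proposition}\label{prop:class}
Let $0<\eps\leq1$. Let $d$ and $\kappa$ be positive integers. Let $Z$ and $A$ be sets of points outside $\cS$ with $|Z|\leq3d$, $|A|\leq3\sqrt d$, and $\kappa|A|\leq4d$. Let $\Sigma\subset K$ be a set of functions of degree $d$ such that, for all $f,f'\in\Sigma$:
\begin{enumerate}
\item the wild special points of $f$ lie in $Z\cup\cS$;
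\item no point of $A$ is special for $f$, and $\ord_P(f-f')\geq\kappa$ for $P\in A$;
\item $f$ has at most $d+\kappa|A|-\eps d$ tame special points.
\end{enumerate}
Then $|\Sigma|=O(q^{\eps d})$, with a constant depending only on $K$, $t$, $\cS$, and $\eps$.
\end{proposition}

The proof occupies \S\S\ref{sec:aux}--\ref{sec:zero}. Set $\sigma=\eps/50$, and let $k$ be an integer that is large in terms of $\eps$. We may assume that $d$ is large in terms of everything that is fixed, and that $\Sigma$ has an element $f_*$.

\subsection{The auxiliary polynomial}\label{sec:aux}
An \emph{exponent} is a finitely supported sequence $\alpha=(\alpha_1,\alpha_2,\dots)$ of non-negative integers. Set $|\alpha|=\sum\alpha_i$ and $\wt\alpha=\sum i\alpha_i$. Put $\omega=\exp(-1/k)$, and give $\alpha$ a probability proportional to $\omega^{\wt\alpha}$. The $\alpha_i$ are then independent, and $\alpha_i=j$ with probability $(1-\omega^i)\omega^{ij}$. The variance of $\alpha_i$ is $\omega^i/(1-\omega^i)^2\leq k^2/i^2$. Let $n$ be an integer nearest to the mean of $|\alpha|$. Then
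\begin{equation}\label{eq:variance}
\E\big[(|\alpha|-n)^2\big]\leq2k^2.
\end{equation}
Set $r=n-50k$. This is positive, since the mean of $\alpha_i$ is at least $k/2i$ for $i\leq k$.

\begin{definition}
An index $i\leq\sigma k$ is \emph{deficient} for $\alpha$ if $\alpha_i<\sigma k/i$. The exponent $\alpha$ is \emph{typical} if
\[ \big||\alpha|-n\big|\leq4k\qquad\text{and}\qquad\sum_{i\text{ deficient}}\frac1i\leq8\sigma\log k. \]
\end{definition}

An index $i\leq\sigma k$ is deficient with probability at most $\lceil\sigma k/i\rceil(1-\omega^i)\leq2\sigma$. So the second condition fails with probability at most $1/4$, by Markov's inequality. The first fails with probability at most $1/8$, by \eqref{eq:variance}. Thus $\alpha$ is typical with probability at least $1/2$.

Set $L=H^0(\overline C,\O((kd+g-1)P_0))$, which has dimension $kd$. For $M\geq0$, let $V_M$ be the space of polynomials
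\[ \Psi(z,y)=\sum_{\wt\alpha\leq M}\ \sum_{0\leq a\leq|\alpha|-r}c_{a,\alpha}\,z^ay^\alpha,\qquad c_{a,\alpha}\in L, \]
in the variables $z$ and $y=(y_1,\dots,y_M)$. We will evaluate them at
\[ z=f,\qquad y_i=y_i(f):=\frac{D_if}{f(f-1)}. \]
Order the monomials in $y$ lexicographically, with $y_M>\dots>y_1$. The \emph{leading exponent} of $\Psi\neq0$ is the largest $\alpha$ that occurs in it.

To study $\Psi$ at special points, introduce variables $u$ and $J=(J_1,\dots,J_M)$, and set
\[ \Psi_0=\Psi\Big(u,\frac{J}{u-1}\Big),\qquad\Psi_1=\Psi\Big(1+u,\frac{J}{1+u}\Big),\qquad\Psi_\infty=u^{-r}\,\Psi\Big(\frac1u,\frac{uJ}{1-u}\Big). \]
All three are power series in $u$. For $\Psi_\infty$, this is the reason for the condition $a\leq|\alpha|-r$. Write $\Psi_s=\sum_{a\geq0}u^a\Psi_{s,a}(J)$. Each $\Psi_{s,a}$ has coefficients in $L$, and its monomials have weight at most $M$.

We identify $J$ with the series $1+\sum J_i\tau^i$ modulo $\tau^{M+1}$, and do the same for two further sets of variables $X$ and $W$. From now on, the sign $\pm$ is $+$ for $s=0,1$ and $-$ for $s=\infty$. Set $\kappa'=\max(\kappa-M,0)$.

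\begin{lemma}\label{lem:aux}
There is an $M$ depending only on $k$ and $\sigma$, and a non-zero $\Psi\in V_M$ with typical leading exponent, such that the following hold for all $s\in\{0,1,\infty\}$, $l\geq1$, and $a\geq0$.
\begin{enumerate}
\item[(T)] The polynomial $\Psi_{s,a}(X^{\pm l})$ has total degree at most $n+lk+a$ in $X_1,\dots,X_M$.
\item[(W)] For $P\in Z$, the polynomial $\Psi_{s,a}\big((1+\tau/\varpi)^{\pm l}W\big)$ lies in $\varpi^{-lk-a}\O_P[W_1,\dots,W_M]$.
\item[(A)] For $P\in A$ and every $\gamma$, the coefficient of $(z-f_*)^a(y-y(f_*))^\gamma$ in $\Psi$ has order at least $\kappa'(r-a-|\gamma|)$ at $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
These are linear conditions over $\overline\F_q$, and we count them. Write $x_+=\max(x,0)$. All sums over $\gamma$ run over the exponents of weight at most $M$.

In (T), only monomials $X^\gamma$ with $\wt\gamma\leq M$ occur. Their coefficients lie in $L$, so the vanishing of one of them imposes at most $kd$ conditions. For given $s$ and $\gamma$, the number of pairs $(l,a)$ with $|\gamma|>n+lk+a$ is
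\[ \sum_{l\geq1}(|\gamma|-n-lk)_+\leq\frac{(|\gamma|-n)^2}{2k}. \]
So (T) imposes at most $\frac32d\sum_\gamma(|\gamma|-n)^2$ conditions.

In (W), we substitute $J_i=\sum_j\binom{\pm l}{j}\varpi^{-j}W_{i-j}$, where $W_0=1$. The elements of $L$ are regular at $P$. Hence a term $\varpi^{-c}W^\gamma$ can occur only if $c+\wt\gamma\leq M$. Let $w(M)$ be the number of $(l,a,c,\gamma)$ with $c>lk+a$ and $c+\wt\gamma\leq M$. Then (W) imposes at most $3|Z|\,w(M)\leq9d\,w(M)$ conditions.

In (A), the coefficients are regular at $P$, and they vanish unless $\wt\gamma\leq M$. So the number of conditions is at most
\[ \kappa|A|\sum_\gamma\sum_{a\geq0}(r-a-|\gamma|)_+\leq4d\sum_\gamma(|\gamma|-n)^2. \]

Filter $V_M$ by the leading exponent. The graded piece of a typical exponent $\alpha$ has dimension $kd(|\alpha|-r+1)\geq46k^2d$. If no solution of the conditions has a typical leading exponent, then the codimension of the space of solutions is at least the sum of these dimensions. It is therefore enough to find an $M$ for which
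\[ \Phi(M)=46k^2\,\#\{\gamma\text{ typical}:\wt\gamma\leq M\}-\frac{11}2\sum_\gamma(|\gamma|-n)^2-9\,w(M) \]
is positive. We do this by averaging over $M$. Set $\Pi=(1-\omega)^{-1}\prod_{i\geq1}(1-\omega^i)^{-1}$. For any non-negative function $F$ of an exponent, we have
\[ \sum_{M\geq0}\omega^M\sum_{\wt\gamma\leq M}F(\gamma)=\Pi\cdot\E[F]. \]
In the same way,
\[ \sum_{M\geq0}\omega^Mw(M)=\Pi\sum_{l\geq1}\sum_{a\geq0}\sum_{c>lk+a}\omega^c=\Pi\,\frac{\omega}{(1-\omega)^2}\sum_{l\geq1}\exp(-l)\leq\Pi k^2. \]
With \eqref{eq:variance}, this gives $\sum_M\omega^M\Phi(M)\geq(23-11-9)\Pi k^2>0$. So $\Phi(M)>0$ for some $M$. The function $\Phi$ depends only on $k$ and $\sigma$.
\end{proof}

\subsection{The order of vanishing at a cover}\label{sec:vanish}
Fix $M$ and $\Psi$ as in Lemma~\ref{lem:aux}. Implied constants may now depend on $k$ and $M$.

\begin{lemma}\label{lem:index}
For every $f\in\Sigma$, the polynomial $\Psi(f,y)\in\overline K[y]$ vanishes at $y=y(f)$ to order at least $r-310k/\eps$.
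\end{lemma}

\begin{proof}
We may assume that the polynomial is non-zero. Let $\mu$ be its order of vanishing. Let $\Theta\in\overline K^\times$ be the lexicographically leading coefficient of the degree $\mu$ part of $\Psi(f,y(f)+\xi)\in\overline K[\xi]$. We will bound $\ord_P\Theta$ at every point and apply the product formula.

A \emph{chart of scale $\rho$} at $P$ is a substitution
\[ \xi_i=e_i\eta_i+E_i(\eta_1,\dots,\eta_{i-1})\qquad(1\leq i\leq M) \]
over the fraction field of $\O_P$, where $\ord_Pe_i=\rho$ and $E_i$ is a polynomial with $E_i(0)=0$. After such a substitution, the leading coefficient of the degree $\mu$ part is $\Theta$ times a product of $\mu$ of the $e_i$. Suppose that we have a chart of scale $\rho_P$ in which all coefficients of $\Psi(f,y(f)+\xi)$ have order at least $r\rho_P-\delta_P$. Then
\begin{equation}\label{eq:local}
\ord_P\Theta\geq(r-\mu)\rho_P-\delta_P.
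\end{equation}
Let $l_\infty=\max(0,-\ord_Pf)$, and let $l$ be the multiplicity of $P$ if $P$ is special. We claim that there are charts with the following values.
\[
\begin{array}{lll}
\hline
\text{Point }P&\rho_P&\delta_P\\
\hline
\text{not special, not in }A\cup\cS&0&0\\
\text{in }A&\kappa'&0\\
\text{tame, not in }\cS&l_\infty-1&50k+lk\\
\text{wild, not in }\cS&l_\infty&lk\\
\text{in }\cS\setminus\{P_0\}&l_\infty&O(1)\\
P_0&l_\infty&kd+O(1)\\
\hline
\end{array}
\]

In the first row, $f$, $y(f)$, and the coefficients of $\Psi$ are regular at $P$, and we take $\xi=\eta$.

For $P\in A$, the operator $D_i$ lowers orders by at most $i$. So $f\equiv f_*$ and $y(f)\equiv y(f_*)$ modulo $\varpi^{\kappa'}$. We take $\xi=\varpi^{\kappa'}\eta$ and apply (A).

Let $P\notin\cS$ be special, with $f(P)=s$. Specialize $u$ to $f$, $f-1$, or $1/f$, according as $s$ is $0$, $1$, or $\infty$. Then $u$ has order $l$. In the substitution that defines $\Psi_s$, the vector $y$ is $J$ times a scalar of order $l_\infty$, and $\Psi$ is $\Psi_s$ times a scalar of order $rl_\infty$. By \eqref{eq:taylor}, applied to $f$ or to $f-1$, the vector $y(f)$ corresponds to
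\[ J=(1+\tau/\varpi)^{\pm l}W_f,\qquad W_f\in1+\tau\O_P[[\tau]]. \]

If $P$ is wild, then $P\in Z$. Replace $W_f$ by $W_f+\sum\eta_i\tau^i$. This defines a chart of scale $l_\infty$. By (W), the coefficients of $u^a\Psi_{s,a}$ in this chart have order at least $-lk$.

If $P$ is tame, then $W_f$ has an $l$th root in $1+\tau\O_P[[\tau]]$. So $J=X_f^{\pm l}$ for some $X_f\in1+\varpi^{-1}\tau\O_P[[\tau]]$. Replace $X_f$ by $X_f+\varpi^{-1}\sum\eta_i\tau^i$. Since $l\neq0$ in $\F_q$, this defines a chart of scale $l_\infty-1$. By (T), the coefficients of $u^a\Psi_{s,a}$ in this chart have order at least $-n-lk$. So those of $\Psi$ have order at least $rl_\infty-n-lk=r(l_\infty-1)-50k-lk$.

Finally, let $P\in\cS$. The chain rule gives $\ord_PD_iF\geq\ord_PF-O(1)$ for $i\leq M$, uniformly in $F\in\overline K$. Taking $F=f$ or $f-1$, we get $\ord_Py_i(f)\geq l_\infty-O(1)$. Let $\xi$ be $\eta$ times a scalar of order $l_\infty$. Since $a\leq|\alpha|-r$, the coefficients of each monomial $f^a(y(f)+\xi)^\alpha$ have order at least $rl_\infty-O(1)$. The elements of $L$ have a pole only at $P_0$, of order less than $kd+g$. This proves the claim.

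By hypothesis (3), the sum $\rho=\sum_P\rho_P$ satisfies
\[ \rho\geq d+\kappa'|A|-(d+\kappa|A|-\eps d)\geq\eps d-3M\sqrt d\geq\eps d/2. \]
The multiplicities of the special points add up to $3d$, so $\sum_P\delta_P\leq154kd+O(1)\leq155kd$. Summing \eqref{eq:local} over $P$ gives $(r-\mu)\rho\leq155kd$, and hence $r-\mu\leq310k/\eps$.
\end{proof}

\subsection{Covers in one congruence class}\label{sec:zero}

\begin{proof}[Proof of Proposition~\ref{prop:class}]
Let $\alpha$ be the leading exponent of $\Psi$. Set $\Psi^{(M)}=\Psi$, and let $\Psi^{(i-1)}$ be the leading coefficient of $\Psi^{(i)}$ as a polynomial in $y_i$. Thus $\Psi^{(i)}\in\overline K[z,y_1,\dots,y_i]$ has degree $\alpha_i$ in $y_i$. Discard from $\Sigma$ the roots of $\Psi^{(0)}(z)$, of which there are at most $M$.

We first show that, for each $f\in\Sigma$, most of the $y_i(f)$ satisfy an equation over the previous ones. Let $\mu_i$ be the order of vanishing of $\Psi^{(i)}(f,y)$ at $y(f)$. Then $\mu_0=0$. Suppose that $\mu_{i-1}$ is finite. Choose a partial Hasse derivative $\partial_i$ of order $\mu_{i-1}$, in the variables $y_1,\dots,y_{i-1}$, such that
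\[ \ell_i(f):=(\partial_i\Psi^{(i-1)})(f,y(f))\neq0. \]
Then
\begin{equation}\label{eq:forced}
(\partial_i\Psi^{(i)})(f,y_1(f),\dots,y_{i-1}(f),y_i)
\end{equation}
is a polynomial in $y_i$ of degree $\alpha_i$, with leading coefficient $\ell_i(f)$. If it vanishes to order $j$ at $y_i(f)$, then $\mu_i\leq\mu_{i-1}+j$. Let $I$ be the set of $i\leq M$ for which $y_i(f)$ is a root of \eqref{eq:forced}. We obtain $\mu_M\leq\sum_{i\in I}\alpha_i$. Since $|\alpha|\leq r+54k$, Lemma~\ref{lem:index} gives
\[ \sum_{i\notin I}\alpha_i\leq400k/\eps. \]
If $i\leq\sigma k$ is not deficient, then $1/i\leq\alpha_i/\sigma k$. As $\alpha$ is typical and $k$ is large, it follows that
\begin{equation}\label{eq:harmonic}
\sum_{i\leq\sigma k,\ i\notin I}\frac1i\leq8\sigma\log k+\frac{400}{\sigma\eps}\leq9\sigma\log k.
\end{equation}
Let $U(R)$ be the number of $i\in\{1,\dots,R\}$ outside $I$. The left side of \eqref{eq:harmonic} is at least $\sum_{R\leq\sigma k}U(R)/(R(R+1))$. If $U(R)>20\sigma R$ for all $R$ between $\sqrt k$ and $\sigma k$, this sum is at least $(10\sigma+o(1))\log k$ as $k\to\infty$, which is a contradiction. So there is an integer $R$ with
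\[ \sqrt k\leq R\leq\sigma k,\qquad U(R)+1\leq21\sigma R. \]

There are $O(1)$ possibilities for the data $(I,R,\partial_1,\dots,\partial_M)$. Fix them, and set $D=\lfloor2d/R\rfloor+1$. The non-zero functions $\ell_i(f)$ have degree $O(d)$. So, for each $f$, only $O(d)$ points are special for $f$ or are zeros of some $\ell_i(f)$. On the other hand, the number of points whose field of definition is $\F_{q^D}$ grows exponentially with $d$. We can therefore choose a set of $O(d)$ such points, outside $\cS$, which contains for each $f$ a point $P$ that is not special for $f$ and is not a zero of any $\ell_i(f)$.

Fix $P$ as well, and consider the vector
\[ \big(f(P),\,y_1(f)(P),\,\dots,\,y_R(f)(P)\big)\in\F_{q^D}^{R+1}. \]
For $i\in I$, evaluate the coefficients of \eqref{eq:forced} at $P$. The result is a non-zero polynomial of degree $\alpha_i$ that depends only on the entries before $y_i(f)(P)$, and has $y_i(f)(P)$ as a root. Hence the vector takes
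\[ O\big(q^{D(U(R)+1)}\big)=O(q^{42\sigma d}) \]
values. If $f$ and $f'$ give the same vector, then $f-f'$ vanishes to order at least $R+1$ at each of the $D$ conjugates of $P$. Since $f-f'$ has at most $2d<(R+1)D$ poles, we get $f=f'$. We conclude that $|\Sigma|=O(d\,q^{42\sigma d})=O(q^{\eps d})$.
\end{proof}

\subsection{The upper bound}\label{sec:sum}
Let $\Delta$ and $S$ be as in the introduction. For $x\in\P^1(K)\setminus\Delta$, set $(x\cdot\Delta)_v=\sum_j(x\cdot\Delta_j)_v$. Let $\cond(x)$ be the sum of the degrees of the places $v\notin S$ with $(x\cdot\Delta)_v>0$. Theorem~\ref{thm:A} is the case $\Delta=\{0,1,\infty\}$ and $S=\emptyset$ of the following result.

\begin{theorem}\label{thm:upper}
Let $\eps>0$. The number of separable $x\in\P^1(K)\setminus\Delta$ of degree $d$ with $\cond(x)\leq d+b$ is $O(q^{b+\eps d})$, uniformly in $b$ and $d$.
\end{theorem}

\begin{proof}
There are $O(q^{2d})$ points of degree $d$. So we may assume that $b\leq2d$, that $\eps\leq1$, and that $d$ is large. Let $K'$ be the splitting field of $\Delta$, and let $\nu\leq6$ be the degree of the corresponding map $\overline C{}'\to\overline C$. Enlarging $S$ changes $\cond(x)$ by $O(1)$. So we may assume that this map is \'etale outside $S$, and that the preimage of $S$ can serve as the set $\cS$ for $K'$.

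The function $f=\varphi(x)\in K'$ is separable, of degree $d'=\nu d+O(1)$. Its special points outside $\cS$ are the points above the places $v\notin S$ with $(x\cdot\Delta)_v>0$. There are $\nu\deg v$ points above such a place, each of multiplicity $(x\cdot\Delta)_v$. Let $Z_0$ be the set of these places at which the multiplicity is divisible by $p$, and let $w$ be its total degree. The number $T$ of tame special points of $f$ satisfies
\[ T\leq d'+\nu(b-w)+O(1). \]
The different of $f$ has order at least $l-1$ at a tame point of multiplicity $l$, and at least $l$ at a wild one. So Riemann--Hurwitz gives $3d'-T\leq2d'+O(1)$. It follows that $b-w\geq-O(1)$.

Choose a place $\mathfrak p\notin S$ of degree $\lfloor\sqrt d\rfloor$ with $(x\cdot\Delta)_{\mathfrak p}=0$, and set
\[ \kappa=\lceil(b-w+\eps d)/\deg\mathfrak p\rceil\geq1. \]
Group the points $x$ according to $d'$, $Z_0$, $\mathfrak p$, and the image of $x$ in $\P^1(\O_{\mathfrak p}/\mathfrak p^\kappa)$. For each of the $O(d)$ values of $w$, there are $O(q^w)$ sets $Z_0$. So the number of groups is at most $q^{b+\eps d+O(\sqrt d)}$.

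Fix a group, and let $Z$ and $A$ be the preimages of $Z_0$ and $\mathfrak p$ in $\overline C{}'$. For large $d$, we have
\[ |Z|\leq3d',\qquad|A|\leq3\sqrt{d'},\qquad\kappa|A|\leq4d',\qquad T\leq d'+\kappa|A|-\eps d'/2. \]
Apply Proposition~\ref{prop:class} to $K'$, with $\eps/2$ in place of $\eps$. It shows that the group has $O(q^{c\eps d})$ elements, for an absolute constant $c$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Campana points on orbifold lines}\label{sec:campana}

We now prove Theorem~\ref{thm:B}, keeping its notation and hypotheses. In this section, $n=2/\chi$, and $G$ is the dihedral, tetrahedral, octahedral, or icosahedral group attached to the weights. This group has order $n$, which is prime to $p$ and divisible by each weight. It acts on $\P^1$ over $\overline\F_q$. The quotient map $\pi_*\colon\P^1\to\P^1$ may be taken to be branched over $0$, $1$, and $\infty$, with indices $m_0$, $m_1$, and $m_\infty$. We label the weights compatibly with $\varphi$.

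\subsection{Uniformizations}
A \emph{uniformization} is a map $\pi\colon\P^1_K\to\P^1_K$ that becomes Galois over $K^{\rm sep}$ and is branched exactly over $\Delta$, with index $m_j$ over $\Delta_j$. We consider uniformizations up to automorphisms of the source. Let $\Aut\pi$ be the group of deck transformations defined over $K$.

\begin{lemma}\label{lem:descent}
Every $x\in\P^1(K)\setminus\Delta$ lies in $\pi(\P^1(K))$ for a unique uniformization $\pi$. It has $|\Aut\pi|$ preimages in $\P^1(K)$.
\end{lemma}

\begin{proof}
Over $K^{\rm sep}$, any two such covers are isomorphic. Indeed, by Abhyankar's lemma, a component of their normalized fiber product is \'etale over both, and $\P^1$ is simply connected. The cover $\varphi^{-1}\pi_*$ is one of them. The pair consisting of this cover and a point above $x$ is thus unique up to a unique isomorphism, so it descends uniquely to $K$. The descended curve has genus $0$ and a rational point. Finally, a deck transformation that carries one rational point above $x$ to another is Galois invariant, since it is unique.
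\end{proof}

For $v\notin S$, let $K_v^{\rm nr}$ be the maximal unramified extension of $K_v$, with ring of integers $\O_v^{\rm nr}\supset\overline\F_q$. Then $\varphi\in\PGL_2(\O_v^{\rm nr})$. We say that $\pi$ is \emph{unramified} at $v$ if it is isomorphic to $\varphi^{-1}\pi_*$ over $K_v^{\rm nr}$. Let $Y(\pi)$ be the set of places outside $S$ at which $\pi$ is ramified. It is finite, since such an isomorphism exists over a finite separable extension of $K$.

Condition \eqref{eq:campana} is open and closed, so we may enlarge $S$ without changing the problem. Fix one uniformization $\pi_0$, and let $K_1$ be the splitting field of its automorphism group scheme $\mathcal G$. Enlarge $S$ so that it is non-empty and $Y(\pi_0)=\emptyset$. Then $K_1/K$ is unramified outside $S$.

\begin{lemma}\label{lem:twists}
The number of uniformizations with $\deg Y(\pi)=y$ is $O(q^yA^y)$, where $A=n^{|\Aut G|}$. For each $v\in S$, the uniformizations fall into finitely many isomorphism classes over $K_v$.
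\end{lemma}

\begin{proof}
There are $O(q^y)$ sets $Y$ of degree $y$. A uniformization with $Y(\pi)=Y$ is the twist of $\pi_0$ by a cocycle with values in $\mathcal G$ that is trivial on the inertia groups outside $S\cup Y$. Up to $O(1)$ choices, this cocycle is determined by its restriction to $K_1$. The restriction is a homomorphism to $G$ that is unramified outside $S\cup Y$. By Grothendieck's description of the prime-to-$p$ fundamental group of a curve \cite[XIII, 2.12]{SGA}, these homomorphisms factor through a group with at most $[K_1:K]\,y+O(1)$ topological generators. Since $[K_1:K]\leq|\Aut G|$, the first statement follows. The second holds because a local field has only finitely many tame extensions of a given degree, so that $H^1(K_v,\mathcal G)$ is finite.
\end{proof}

\subsection{The local structure of a uniformization}
Identify the tangent bundle of the target with $\O(2)$, and let $\mathcal T$ be the tangent bundle of the source. Since $n\chi=2$, comparing divisors shows that
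\[ \vartheta=\frac{(d\pi)^{\otimes n}}{\pi^*\prod_jF_j^{\,n-n/m_j}}\colon\ \mathcal T^{\otimes n}\longrightarrow\pi^*\O(2) \]
is an isomorphism. A \emph{model} at $v$ is a coordinate on the source over $K_v$, up to $\PGL_2(\O_v)$. For $z\in\P^1(K_v)$, a model gives a lattice in $\mathcal T_z$, while the fiber of $\O(2)$ at $\pi(z)$ has its standard lattice. With respect to these lattices, set
\[ a_v(z)=\frac1n\ord_v\vartheta(z). \]
This is a locally constant function on $\P^1(K_v)$. A \emph{disc} is a translate of $\O_v\subset\P^1(K_v)$ under $\PGL_2(K_v)$. Its \emph{adapted model} is given by a coordinate in which the disc is $\O_v$. We use the same words over $K_v^{\rm nr}$.

\begin{lemma}\label{lem:local}
Let $\pi$ be a uniformization, and let $v\notin S$.
\begin{enumerate}
\item Suppose that $v\notin Y(\pi)$. Then $\pi(z)$ satisfies \eqref{eq:campana} at $v$ for all $z\in\P^1(K_v)$. There is a model with $a_v=0$, which is the standard one for almost all $v$. In this model, two distinct points of $\P^1(K)$ with inseparable images have local intersection multiplicity divisible by $p$.
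\item Suppose that $v\in Y(\pi)$. If $z\in\P^1(K_v)$ and $\pi(z)\notin\Delta$, then $m_j\nmid(\pi(z)\cdot\Delta_j)_v$ for some $j$. The set of $z\in\P^1(K_v)$ for which $\pi(z)$ satisfies \eqref{eq:campana} at $v$ is a disjoint union of at most two discs. In the model adapted to one of them, $|a_v|\leq2$ everywhere, and $a_v$ is a positive constant on that disc.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $K_v^{\rm sep}$, there is a coordinate $w$ on the source with $\varphi\pi=\pi_*(w)$. Since $\pi_*$ has constant coefficients, we have $a_v=0$ in the model given by $w$.

(1) Here we can take $w$ to be defined over $K_v^{\rm nr}$. The ramification indices of $\pi_*$ show that $(\pi(z)\cdot\Delta_j)_v$ is a multiple of $m_j$ or is infinite. The model given by $w$ is the only one in which the ramification points of $\pi$ have distinct reductions. So it descends to $\O_v$, and it is standard for almost all $v$. If $\pi_*(w(z))$ is a $p$th power, then $dw(z)=0$, because $\pi_*$ is separable with constant coefficients. So $w(z)$ is a $p$th power or $\infty$. This gives the last statement.

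(2) The Galois group of $K_v^{\rm nr}$ acts on $w$ through a non-trivial subgroup of $G$, which is cyclic because $p\nmid n$. After a constant change of $w$, we may assume that this subgroup fixes $0$ and $\infty$. The stabilizers of these two points in $G$ are cyclic and contain it. So both are equal to $\mu_m$, where $m$ is one of the weights. Let $\varpi$ be a uniformizer of $K_v$. By Kummer theory, $\varpi^{-i/m}w$ is defined over $K_v^{\rm nr}$ for some $i$ with $0<i<m$.

Thus, for $z\in\P^1(K_v^{\rm nr})$, the order of $w(z)$ lies in $i/m+\Z$ or is infinite. It follows that $\pi(z)$ meets a point of $\Delta$ of weight $m$ with multiplicity $m\,|\ord w(z)|$. When finite, this is not a multiple of $m$. Condition \eqref{eq:campana} holds exactly on the two discs
\[ B^+=\{\ord w\geq1+i/m\},\qquad B^-=\{\ord w^{-1}\geq2-i/m\}. \]
By symmetry, it is enough to treat $B^+$.

Suppose that $B^+$ contains a point of $\P^1(K_v)$. A Galois conjugate of $B^+$ is then a disc that meets $B^+$ and lies in $B^+\cup B^-$. Two discs that meet and do not cover $\P^1(K_v^{\rm nr})$ are nested. Since the Galois orbit of a disc is finite, $B^+$ is Galois stable. In a coordinate over $K_v$, either $B^+$ or its complement has the form $c+\varpi^j\O_v^{\rm nr}$. By stability, the Laurent coefficients of $c$ below order $j$ lie in the residue field of $v$. So we may take $c\in K_v$, and $B^+$ comes from a disc over $K_v$.

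Over $K_v^{\rm nr}$, the adapted model is given by $\xi=\varpi^{-a}w$, where $a=1+i/m$. Comparing the tangent lattices of $\xi$ and $w$, we find
\[ a_v=a+2\min(0,\ord\xi)-2\min(0,\ord w). \]
This lies in $[-a,a]$ and equals $a$ on $B^+$.
\end{proof}

For $v\in S$, partition $\pi^{-1}(\Omega_v)\subset\P^1(K_v)$ into finitely many discs. Take them so small that $\lambda_v\circ\pi$ is constant on each disc, and so is $a_v$ in the adapted model. By Lemma~\ref{lem:twists}, we can do this with $O(1)$ discs and with $|a_v|=O(1)$ on all of $\P^1(K_v)$, uniformly in $\pi$.

\subsection{Counting points in a cell}

\begin{definition}
A \emph{cell} $\cell$ consists of a uniformization $\pi$ and a choice of one of the discs $B_v$ above for each $v$ in $T=S\cup Y(\pi)$. Its \emph{points} are the $z\in\P^1(K)$ that lie in every $B_v$. Its \emph{level} is $y=\deg Y(\pi)$.
\end{definition}

Let $N_\cell(d)$ be $|\Aut\pi|^{-1}$ times the number of points $z$ of $\cell$ such that $\pi(z)$ lies outside $\Delta$, is separable, and has height $d$. By Lemmas~\ref{lem:descent} and~\ref{lem:local}, we have $N(d)=\sum_\cell N_\cell(d)$.

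The adapted models at $v\in T$ and the models of Lemma~\ref{lem:local}(1) at $v\notin T$ define a $\P^1$-bundle $X_\cell\to C$. The points of $\cell$ are the sections that avoid one marked rational point in each fiber over $T$. The self-intersection $z^2$ of a section is the degree of the relative tangent bundle on it. So the product formula, applied to $\vartheta(z)$, gives
\begin{equation}\label{eq:selfint}
z^2=\chi\deg\pi(z)-\sum_{v\in T}a_v(z)\deg v.
\end{equation}
In particular, every section has $z^2\geq-2y-O(1)$. For points of $\cell$, equation \eqref{eq:selfint} becomes
\[ z^2=\chi\,h(\pi(z))-a(\cell), \]
where $a(\cell)$ depends only on the cell, and $a(\cell)\geq-O(1)$.

All sections have self-intersection of the same parity. So the heights of the images of the points of $\cell$ lie in a single class modulo $n$, which we call the \emph{class} of $\cell$. By weak approximation, $\cell$ has points that do not lie over $\Delta$. With $c_K$ as in Lemma~\ref{lem:ruled}, set
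\[ c_\cell(d)=\frac{c_K\,q^{-a(\cell)}}{|\Aut\pi|}\prod_{v\in T}\frac{q_v}{q_v+1} \]
if $d$ lies in the class of $\cell$, and $c_\cell(d)=0$ otherwise.

\begin{proposition}\label{prop:cell}
For $d\geq0$ and a cell $\cell$ of level $y$, we have
\[ N_\cell(d)=c_\cell(d)q^{\chi d}+O(q^{\chi d/2+5y}), \]
with a constant independent of the cell.
\end{proposition}

\begin{proof}
We may assume that $d$ lies in the class of $\cell$. Set $s=\chi d-a(\cell)$. Lemma~\ref{lem:ruled}, with $e=2y+O(1)$, gives the stated formula for all points of $\cell$ with $z^2=s$. At most $3n$ of them lie over $\Delta$.

It remains to bound those with inseparable image. Choose a place $v\notin T$ with
\[ s/p<\deg v\leq\chi d/p+y+O(1). \]
Two distinct sections of self-intersection $s$ have intersection number $s$, because their difference is numerically a multiple of a fiber. If both have inseparable image and they meet over $v$, then Lemma~\ref{lem:local}(1) gives $s\geq p\deg v$, which is false. So there are at most $q_v+1=O(q^{\chi d/2+y})$ such sections.
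\end{proof}

\subsection{Putting the cells together}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $N_y(d)$ and $c_y(d)$ be the sums of $N_\cell(d)$ and $c_\cell(d)$ over the cells of level $y$. There are $O(q^y(2A)^y)$ such cells, by Lemmas~\ref{lem:twists} and~\ref{lem:local}. Setting $\gamma=7+\log_2A$, we get
\begin{equation}\label{eq:small}
N_y(d)=c_y(d)q^{\chi d}+O(q^{\chi d/2+\gamma y}).
\end{equation}

Let $m$ be the largest weight, and let $x$ be a Campana point counted by $N_y(d)$. At each $v\in Y(\pi)$, Lemma~\ref{lem:local}(2) gives $(x\cdot\Delta_j)_v\geq m_j+1$ for some $j$. Therefore
\[ \cond(x)\leq\sum_j\sum_{v\notin S}\frac{(x\cdot\Delta_j)_v}{m_j}\deg v-\frac ym\leq(1+\chi)\deg x-\frac ym+O(1). \]
Since $\deg x=d+O(1)$, Theorem~\ref{thm:upper} gives, for every $\eps>0$ and uniformly in $y$,
\begin{equation}\label{eq:large}
N_y(d)=O(q^{\chi d-y/m+\eps d}).
\end{equation}

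We bound $c_y$ by comparing the two estimates. Every class modulo $n$ contains a $d$ with $n(\gamma+1)y<d\leq n(\gamma+1)y+n$. For this $d$, and for $\eps=1/(2mn(\gamma+1))$, equations \eqref{eq:small} and \eqref{eq:large} give
\[ c_y(d)=O(q^{-y/m+\eps d}+q^{-y})=O(q^{-y/(2m)}). \]
As $c_y$ has period $n$, the last bound holds for all $d$. Hence the sum
\begin{equation}\label{eq:constant}
c(d)=\sum_\cell c_\cell(d)
\end{equation}
converges. It is positive exactly when $d$ lies in the class of some cell, that is, when some Campana point has height congruent to $d$ modulo $n$.

Finally, set $y_0=\chi d/(4\gamma)$. Use \eqref{eq:small} for $y\leq y_0$, and use \eqref{eq:large} with $\eps=\chi/(8\gamma m)$ for $y>y_0$. We obtain
\[ N(d)=c(d)q^{\chi d}+O(q^{3\chi d/4})+O(q^{\chi d-y_0/(2m)}). \]
This proves the theorem with $\delta=\chi/(8\gamma m)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:squareful}]
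Take $K=\F_q(t)$ and $\Delta=\{0,1,\infty\}$ with weights $(2,2,2)$. Let $S$ consist of the infinite place, with no condition there, and let $h=\deg$. Each Campana point comes from $q-1$ triples. The $p$th power of any non-constant function is a Campana point. Since $p$ is odd, the degrees of these points cover all classes modulo $4$, so $c(d)>0$.
\end{proof}

\begin{remark}\label{rem:necessary}
Take $K=\F_q(t)$, $\Delta=\{0,1,\infty\}$, and $S=\emptyset$. If $p$ is at least the largest weight, then every non-constant $p$th power is a Campana point. For $p\mid d$, there are about $q^{2d/p}$ of these of degree $d$. They outnumber the separable points when $p<2/\chi$, for instance for the weights $(2,3,5)$ and $7\leq p\leq59$.

If instead $p=2$ and the weights are $(2,2,2)$, then every tame special point of a Campana point has multiplicity at least $3$. So there are at most $d$ tame special points, whereas Riemann--Hurwitz requires at least $d+2$ for a separable map. In this case $N(d)=0$ for all $d$.
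\end{remark}

\section{Triples with small radicals}\label{sec:abc}

This section contains the proof of Theorem~\ref{thm:C}. For a triple as in the theorem, the function $f=-a_1/a_3$ is separable and has at most $(1+\theta)\deg f+1$ special points. So the upper bound follows from Theorem~\ref{thm:A}. For the lower bound, we follow Kane \cite{Kan} in making each $a_i$ divisible by a high power of a prime. We use Frobenius to control the shape of the resulting lattice.

Fix $\eta>0$ with $\eta<\min\alpha_i$ and $3\eta<\theta$. Let $Q$ be a power of $p$ with $\sqrt d\leq Q<p\sqrt d$, and set $n_i=\lceil(1-\alpha_i+\eta)d/Q\rceil$. Each $n_i$ has order of magnitude $\sqrt d$. We may assume that $n_3$ is the largest. For distinct monic primes $\pi_i$ of degree $n_i$, consider the rank two module
\[ \Lambda=\{(a_1,a_2,a_3)\in\F_q[t]^3:\ a_1+a_2+a_3=0,\ \pi_i\mid a_i\}. \]
It has a reduced basis, that is, a basis whose leading coefficient vectors are independent. The degrees $\delta_1\leq\delta_2$ of the basis vectors add up to $n_1+n_2+n_3$.

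We claim that the primes can be chosen so that
\begin{equation}\label{eq:balanced}
\delta_2\leq\max\Big(n_3,\ \frac{n_1+n_2+n_3}2+O(\log d)\Big).
\end{equation}
Fix $\pi_1$ and $\pi_2$, and let $j<n_1+n_2$. A non-zero element of $\Lambda$ of degree at most $j$ has $a_3\neq0$, so it can exist only if $j\geq n_3$. In that case there are $q^{2j+2-n_1-n_2}$ candidates for $(a_1,a_2)$. Each non-zero candidate allows at most one $\pi_3$, since $j<2n_3$. There are at least $q^{n_3}/(2n_3)$ primes of degree $n_3$. So we can choose $\pi_3$ with $\delta_1\geq\min(n_1+n_2,\ (n_1+n_2+n_3)/2-O(\log d))$. This proves \eqref{eq:balanced}.

Let $e_1$ and $e_2$ be the entrywise $Q$th powers of the basis vectors. Consider the triples
\[ (a_1,a_2,a_3)=h_1e_1+h_2e_2,\qquad\deg h_i\leq d-Q\delta_i. \]
Their number is $q^{(\theta-3\eta)d+O(\sqrt d)}$. By \eqref{eq:balanced}, both bounds $d-Q\delta_i$ are at least a positive constant times $d$.

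At least half of the pairs $(h_1,h_2)$ are coprime. For such a pair, the only possible common prime factors of the $a_i$ are $\pi_1$, $\pi_2$, and $\pi_3$. Divisibility of the whole triple by $\pi_i$ is a non-trivial linear condition on $(h_1,h_2)$ modulo $\pi_i$, so it holds for a proportion $o(1)$ of the pairs. The triple consists of $p$th powers only if $h_1$ and $h_2$ are $p$th powers, which is again a proportion $o(1)$. Finally, the leading coefficient vectors of $e_1$ and $e_2$ span the plane $a_1+a_2+a_3=0$. So all but a proportion $o(1)$ of the triples have $\deg a_i\geq d-\sqrt d$ for each $i$.

For the remaining triples, $\pi_i^Q$ divides $a_i$. Hence, for large $d$,
\[ \deg\rad a_i\leq d-(Q-1)n_i\leq(\alpha_i-\eta)d+O(\sqrt d)\leq\alpha_i\deg a_i. \]
We have found $q^{(\theta-3\eta)d+O(\sqrt d)}$ triples of the required kind. Letting $\eta\to0$ completes the proof. \qed

\appendix
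\section{Sections of ruled surfaces}\label{sec:ruled}

The following is Schanuel's count for $\P^1$ over a function field, with its dependence on the surface made explicit. Let $h_K$ be the class number of $K$, and let $\zeta_K$ be its zeta function.

\begin{lemma}\label{lem:ruled}
Let $e\geq0$, and let $X\to C$ be a $\P^1$-bundle whose sections all have self-intersection at least $-e$. Let $T$ be a finite non-empty set of places, and mark a rational point in the fiber over each $v\in T$. Let $s$ be an integer with the same parity as the self-intersections of the sections. Then the number of sections of self-intersection $s$ that avoid the marked points is
\[ c_K\,q^s\prod_{v\in T}\frac{q_v}{q_v+1}+O_K\big(q^{s/2+3e/2+2\deg T}\big),\qquad c_K=\frac{h_Kq^{2-2g}}{(q-1)\zeta_K(2)}. \]
\end{lemma}

\begin{proof}
Write $X$ as the bundle of lines in a rank two bundle $V$. Sections of self-intersection $s$ are line sub-bundles $\mathcal L\subset V$ such that $W=V\otimes\mathcal L^{-1}$ has degree $s$. There are $h_K$ choices for the isomorphism class of $\mathcal L$. For each, we count the nowhere vanishing sections of $W$ whose value at every $v\in T$ lies outside the marked line, and divide by $q-1$. By M\"obius inversion, the count is $\sum_E\mu(E)R(E)$. Here $E$ runs over the effective divisors disjoint from $T$, and $R(E)$ is the number of sections of $W(-E)$ with values outside the marked lines.

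Set $s'=s-2\deg E$ and $s_0=e+2\deg T+4g$. Every line sub-bundle of $W(-E)$ has degree at most $(s'+e)/2$. So $R(E)=0$ if $s'<-e$. If $s'>s_0$, then $H^1(W(-E-T))=0$ by Serre duality, and hence
\[ R(E)=q^{s'+2-2g}\prod_{v\in T}(1-q_v^{-1}). \]
If $s'\leq s_0$, then $W(-E)$ embeds in a twist of degree between $s_0+1$ and $s_0+O(1)$, so $R(E)=O(q^{s_0})$.

There are $O(q^j)$ effective divisors of degree $j$. So the terms with $-e\leq s'\leq s_0$ contribute $O(q^{(s+e)/2+s_0})$. Extending the displayed formula to all $E$ changes the sum by $O(q^{(s+s_0)/2})$. The resulting main term is
\[ q^{s+2-2g}\prod_{v\in T}(1-q_v^{-1})\prod_{v\notin T}(1-q_v^{-2}), \]
and multiplying by $h_K/(q-1)$ gives the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} S.~Arango-Pi\~neros, \emph{Counting primitive integral solutions to spherical generalized Fermat equations}, arXiv:2508.13093.

\bibitem{BD} C.~Bernert and Y.~Diao, \emph{Sums of three and four squarefull numbers}, arXiv:2612.27163.

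\bibitem{Beu} F.~Beukers, \emph{The Diophantine equation $Ax^p+By^q=Cz^r$}, Duke Math. J. \textbf{91} (1998), 61--88.

\bibitem{BCPZZ} J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang, and K.~Z.~Zheng, \emph{Algorithmic list decoding of Reed--Solomon codes up to capacity}, arXiv:2609.08005.

\bibitem{BVV} T.~D.~Browning and K.~Van Valckenborgh, \emph{Sums of three squareful numbers}, Exp. Math. \textbf{21} (2012), 204--211.

\bibitem{CLT} Q.~Chen, B.~Lehmann, and S.~Tanimoto, \emph{Manin's conjecture for semi-integral curves and $\mathbb A^1$-connectedness}, arXiv:2605.19898.

\bibitem{DG} H.~Darmon and A.~Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. \textbf{27} (1995), 513--543.

\bibitem{Dem} J.-P.~Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. \textbf{7} (2011), 1165--1207.

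\bibitem{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf, and M.~Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. \textbf{42} (2013), 2305--2328.

\bibitem{EL} P.~Erd\H os and J.~Lehner, \emph{The distribution of the number of summands in the partitions of a positive integer}, Duke Math. J. \textbf{8} (1941), 335--345.

\bibitem{Fri} B.~Fristedt, \emph{The structure of random partitions of large integers}, Trans. Amer. Math. Soc. \textbf{337} (1993), 703--735.

\bibitem{SGA} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA~1)}, Lecture Notes in Math., vol.~224, Springer, 1971.

\bibitem{HB} D.~R.~Heath-Brown, \emph{Counting square-full solutions to $x+y=z$}, arXiv:2601.07817.

\bibitem{Kan} D.~M.~Kane, \emph{On the number of ABC solutions with restricted radical sizes}, J. Number Theory \textbf{154} (2015), 32--43.

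\bibitem{Maz} B.~Mazur, \emph{Questions about powers of numbers}, Notices Amer. Math. Soc. \textbf{47} (2000), 195--202.

\bibitem{OAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, 11 December 2026.

\bibitem{PSTV} M.~Pieropan, A.~Smeets, S.~Tanimoto, and A.~V\'arilly-Alvarado, \emph{Campana points of bounded height on vector group compactifications}, Proc. Lond. Math. Soc. \textbf{123} (2021), 57--101.

\bibitem{Poo} B.~Poonen, \emph{The projective line minus three fractional points}, lecture slides, 2006.

\bibitem{Shu} A.~Shute, \emph{On the leading constant in the Manin-type conjecture for Campana points}, arXiv:2104.14946.

\end{thebibliography}

\end{document}
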